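\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Kb}{\overline{K}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sfq}{\mathsf{q}}
\newcommand{\arith}{\mathrm{arith}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\spec}{\mathrm{spec}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\ICN}{\mathrm{IndCoh}_{\mathrm{Nilp}}}
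\newcommand{\Dmod}{\textup{D-mod}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\Four}{Four}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{discussion}[theorem]{}

\begin{document}
\title{Geometric Langlands for arithmetic $D$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a non-restricted geometric Langlands equivalence for $\GL_n$ in characteristic $p$,
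with $p$-adic coefficients. For a smooth projective curve over a finite field, the category of
all solid arithmetic $D$-modules on $\Bun_n$ is equivalent to the category of ind-coherent
sheaves with nilpotent singular support on the stack of convergent isocrystals of rank $n$.
There is no condition on $p$, on $n$ or on the genus. The proof identifies arithmetic
$D$-modules on $\Bun_n$ with those $D$-modules on a lift to characteristic $0$ whose Hecke
transform converges along the curve.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$.

\subsection{Geometric Langlands and the choice of a sheaf theory}
For a smooth projective curve in characteristic $0$, the geometric Langlands correspondence is
an equivalence
\[
\bL\colon \Dmod(\Bun_G)\cong \ICN(\LS_{\check G}),
\]
proved in \cite{GLC}; see \cite{Sch26} for a survey. It describes \emph{all} $D$-modules on
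$\Bun_G$ in terms of the moduli stack of \emph{all} local systems.

In characteristic $p$, the $\ell$-adic form of the correspondence is restricted on both sides
\cite{AGKRRV}. Automorphic sheaves are required to have nilpotent singular support, and local
systems are only allowed to vary with constant semisimplification. This is tied to the failure
of the categorical K\"unneth formula for $\ell$-adic sheaves.

\subsection{Arithmetic $D$-modules as a sheaf theory}
Let $K$ be a $p$-adic field with ring of integers $V$ and residue field $k$. Starting from a
ring stack of Scholze \cite[Lecture XII]{Sch23}, Qin \cite{Qin26} attaches to a $k$-variety $Z$
its arithmetic de Rham stack $Z^{\arith/K}$. Sheaves on this stack are a solid version of
Berthelot's arithmetic $D$-modules, and its vector bundles are overconvergent isocrystals. This
theory has six operations, and it satisfies the K\"unneth formula. Qin expects that it gives a
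non-restricted geometric Langlands correspondence, whose spectral side is the moduli of bundles
on the arithmetic de Rham stack of the curve \cite[Remark 4.1.26]{Qin26}.

\subsection{Main results of the paper}
We formulate such a correspondence and prove it for $\GL_n$.

Let $X_k$ be a smooth projective geometrically connected curve over the finite field $k$, and
choose a smooth projective lift $X$ over $V$, which always exists. Let $\Bun_n$ be the stack of
vector bundles of rank $n$ on $X$. Let $\LS_n$ be the derived stack of flat bundles of rank $n$
on $X_{\Kb}$, with universal object $\sigma$. All categories have solid $\Kb$-vector spaces as
coefficients. We write $D(\Bun_n)$ for the category of algebraic $D$-modules on the generic
fiber, and $D^\dagger(\Bun_n)$ for the category of sheaves on the arithmetic de Rham stack of
the special fiber.

\begin{definition}[Definition \ref{def:LSconv}]
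The \emph{stack of convergent isocrystals} $\LS_n^{\conv}\subset\LS_n$ is the subfunctor, on
solid $\Kb$-algebras, of those families of flat bundles which descend to $X_k^{\arith/K}$.
\end{definition}

Its $\Kb$-points are the convergent isocrystals of rank $n$ on $X_k$. It is cut out by an
idempotent algebra $\cO^{\conv}$ on $\LS_n$, and $\ICN(\LS_n^{\conv})$ denotes the category of
$\cO^{\conv}$-modules in $\ICN(\LS_n)$.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
For every $p$, $n$ and $X_k$ there is an equivalence of categories
\[
\bL^\dagger\colon D^\dagger(\Bun_n)\cong\ICN(\LS_n^{\conv}),
\]
which takes the Hecke functor of the standard representation to the tensor product with the
universal convergent isocrystal.
\end{theorem}

No holonomicity, Frobenius structure or condition on the singular support is imposed on the
left side. The theorem is obtained by combining \cite{GLC} with a comparison between the two
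characteristics. Extension of scalars from $\cD$ to $\cD^\dagger$ defines a specialization
functor $\Sp\colon D(\Bun_n)\to D^\dagger(\Bun_n)$. Let $\iota$ be its right adjoint.

\begin{theorem}[Theorems \ref{thm:loc} and \ref{thm:main}]\label{intro:comparison}
The functor $\iota$ is fully faithful. An object of $D(\Bun_n)$ lies in its image if and only if
its Hecke transform, a $D$-module on $\Bun_n\times X$, is an arithmetic $D$-module in the
direction of $X$.
\end{theorem}

Full faithfulness is not formal, because $\Bun_n$ is not separated. As a toy model, take
$\operatorname{Spec}V$ with its closed point doubled. The generic fiber is one point and the
special fiber is two points, so $\iota$ is not fully faithful.

The description of the image is the main difficulty. In the restricted setting, what
specialization may lose is a set of connected components of the spectral side, and these are
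detected by points. Here it may lose part of an idempotent algebra, and points do not suffice to
exclude this. The key statement is the following.

\begin{theorem}[Theorem \ref{thm:whit}]
Let $M\in D(\Bun_n)$ have a Hecke transform which converges along $X$, and suppose that
$\Sp M=0$. Then the first Whittaker coefficient of $M$ vanishes.
\end{theorem}

Let us indicate the proof. Specialization does not commute with taking stalks, so we cannot
apply it directly to the Whittaker integral. Instead we realize the coefficient as a stalk of an
object $W$ on the stack of torsion sheaves, at the point $\cO_\Delta^{\oplus n}$ for a large
divisor $\Delta$. The object $W$ comes from $M$ through Laumon's chain of Fourier transforms.
Following supports along this chain, we find that $\Sp W$ vanishes at $\cO_\Delta^{\oplus n}$.
On the other hand, the hypothesis on the Hecke transform and Springer theory give
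$W=\iota\Sp W$, and for such objects this stalk can be computed after specialization.

One consequence is that arithmetic Hecke eigensheaves exist and are unique in arbitrary analytic
families of irreducible convergent isocrystals (Corollary \ref{cor:eigen}). Another is that the
convergent part of the de Rham geometric Langlands category of $X_{\Kb}$ depends only on the
reduction of the curve (Corollary \ref{cor:lift}).

\begin{remark}
We treat only $\GL_n$. The functor $\bL^\dagger$ is built from the lift $X$, and we do not
compare the functors attached to different lifts. The two large external inputs are the
foundations in \cite{Qin26} and the theorem of \cite{GLC}. What we take from them is stated in
Sections \ref{ss:arith} and \ref{ss:char0}.
\end{remark}

\subsection{Relation to other work}
The closest earlier work is that of Gaitsgory--Raskin \cite{GR25}. They deduce the restricted
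$\ell$-adic equivalence from characteristic $0$, in full for $\GL_n$ and over a union of
connected components in general. The remaining components are treated in \cite{OAI26}, under
conditions on the characteristic. We borrow from \cite{GR25} the plan of showing that
specialization is a localization by proving acyclicity of the diagonal with a contraction
principle. Section \ref{s:loc} carries out this plan for $\cD^\dagger$-modules. The
determination of the kernel in Sections \ref{s:whit} and \ref{s:main} requires a different
argument.

The chain of Fourier transforms is due to Drinfeld and Laumon \cite{Lau87}; see also
\cite{FGV02}. Our use of Harder--Narasimhan truncations follows \cite{DG15}. Proposition
\ref{prop:hyp} is an analogue of the theorem of Richarz that hyperbolic localization commutes
with nearby cycles \cite{Ric19}.

With $p$-adic coefficients, Abe \cite{Abe18} proved the Langlands correspondence for
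$F$-isocrystals at the level of functions, and Xu--Zhu \cite{XZ22} studied arithmetic Hecke
eigensheaves for certain rigid ramification data. Viguier \cite{Vig22} constructed a
Fourier--Mukai transform for differential operators of level $0$ on formal abelian schemes.
Oh--Shimizu \cite{OS25} constructed adic moduli stacks of isocrystals. The equivalence of
Bezrukavnikov--Braverman \cite{BB07} has coefficients of characteristic $p$ and holds over a
dense open part of the Hitchin base.

\subsection{Organization of the paper}
Section \ref{s:recoll} recalls arithmetic $D$-modules and defines specialization. Section
\ref{s:gm} studies its behavior under $\Gm$-actions, and Section \ref{s:loc} proves that $\iota$
is fully faithful. The spectral side is introduced in Section \ref{s:spec}. Section \ref{s:whit}
contains the vanishing of the Whittaker coefficient, and Section \ref{s:main} deduces the
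equivalence and its applications.

\subsection*{Notations and conventions}
Categories are stable presentable $\infty$-categories, and functors are derived. Let $\cS$ be
the category of $\Kb$-modules in $D_\blacksquare(K)$, where $\Kb$ is the colimit of the finite
extensions of $K$. For a $\Kb$-linear category $\mathcal C$ we put
$\mathcal C_\blacksquare=\mathcal C\otimes_{\Kb}\cS$. Other tensor products of categories are
taken over $\cS$. Replacing $K$ by a finite extension changes none of our categories. So we
assume that $K$ contains $\pi$ with $\pi^{p-1}=-p$, that $\Omega=\Omega^1_{X/V}$ has a chosen
square root, and that $X(k)$ is as large as we need. The genus is $g$.

A \emph{smooth stack} is a smooth Artin stack over $V$ with affine diagonal. A \emph{chart} is
an affine $V$-scheme admitting an \'etale map to an affine space. A chart of $Y$ is a chart with
a smooth map to $Y$. We put $D(Y)=\Dmod(Y_{\Kb})_\blacksquare$. We write $f^*$ for the pullback
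of $D$-modules which lifts the pullback of $\cO$-modules (a shift of $f^!$), and $f_*$ for de
Rham pushforward. \emph{Cohomological shifts are omitted.} Thus $f_*$ is right adjoint to $f^*$
when $f$ is smooth, and left adjoint to it when $f$ is proper. We push forward only along
quasi-compact maps with unipotent relative stabilizers, for which base change and the projection
formula hold \cite{DG13}.

\section{Recollections on arithmetic $D$-modules}\label{s:recoll}

\subsection{Sheaves on the arithmetic de Rham stack}\label{ss:arith}
For a separated $k$-scheme $Z$ of finite type, put
$D^\dagger(Z)=D(Z^{\arith/K})\otimes_K\Kb$. We denote the pullback along $f$ by $f^\dagger$, and
its right adjoint by $f_\dagger$.

\begin{discussion}\label{facts}
We use the following results of \cite[Section 2.1 and Theorems 3.1.8, 3.3.2, 4.1.24]{Qin26}.
\begin{enumerate}
\item The functor $D^\dagger$ satisfies $h$-descent and the categorical K\"unneth formula.
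\item If $f$ is smooth, then $f_\dagger$ satisfies base change and the projection formula.
Pullback along $\bA^1_Z\to Z$ is fully faithful.
\item (Excision) If $i$ is a closed immersion with open complement $j$, then $i^\dagger$ has a
fully faithful left adjoint $i_\natural$, and there is a triangle
$i_\natural i^\dagger N\to N\to j_\dagger j^\dagger N$.
\item Vector bundles on $X_k^{\arith/K}$ are the same as convergent isocrystals on $X_k$.
\end{enumerate}
For a smooth stack $Y$, the stack $Y_k^{\arith/K}$ is defined by descent from charts. Its
category of sheaves is $D^\dagger(Y)=\varprojlim_S D^\dagger(S_k)$, with $S$ running over the
charts of $Y$.
\end{discussion}

\begin{definition}
The \emph{support} of $N\in D^\dagger(Z)$ is the set $\Supp N$ of points $\xi\in Z$ such that
$N$ is nonzero on every dense open subscheme of the closure of $\xi$.
\end{definition}

By generic flatness and descent, $\Supp f^\dagger N=f^{-1}\Supp N$. So the support of an object
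of $D^\dagger(Y)$ is defined as a subset of $Y_k$. By excision and noetherian induction, $N$
vanishes on every locally closed subscheme which does not meet $\Supp N$.

Let $S$ be a chart with coordinates $x_1,\dots,x_m$. Let $\cO_S$ and $\cD_S$ be the rings of
functions and of differential operators on $S_{\Kb}$. Let $\cO_S^\dagger$ be the weak completion
of the ring of $S$, tensored with $\Kb$. It is the ring of functions of a dagger space
$S^\dagger$. The ring of arithmetic differential operators is
\[
\cD_S^\dagger=\cO_S^\dagger\otimes\Kb\langle\partial_1/\pi,\dots,\partial_m/\pi\rangle^\dagger .
\]
This agrees with the description by divided powers, because $|r!|$ and $|\pi|^r$ differ by a
factor which is at most linear in $r$. Both $\cO^\dagger$ and $\cD^\dagger$ take products of
charts to tensor products. Exact sequences of finite modules over a dagger algebra are strict,
hence exact as sequences of solid modules. Together with the flatness of weak completion, this
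gives
\begin{equation}\label{eq:finite}
\cO_{S'}^\dagger=\cO_{S'}\otimes_{\cO_S}\cO_S^\dagger\qquad\text{if $S'\to S$ is finite.}
\end{equation}
The case of the diagonal shows that $\cO_S^\dagger$ is an idempotent $\cO_S$-algebra.

\begin{proposition}\label{prop:chart}
Pullback from $S_k^{\arith/K}$ to the algebraic de Rham stack of $S^\dagger$ identifies
$D^\dagger(S)$ with the category of $\cD_S^\dagger$-modules. This is a full subcategory of
$D(S)$, stable under colimits and tensor products. For a map of charts $f\colon S'\to S$ one has
$f^\dagger N=\cO^\dagger_{S'}\otimes f^*N$.
\end{proposition}

\begin{proof}
For $S=\bA^m$ this is \cite[Proposition 4.2.19 and Remark 4.2.20]{Qin26}, together with the
idempotence of $\cO_S^\dagger$. If $S\to\bA^m$ is \'etale, then by Hensel's lemma $S^\dagger$ is
the pullback of $S_k^{\arith/K}$ along the cover $(\bA^m)^\dagger\to(\bA^m_k)^{\arith/K}$. Hence
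$D^\dagger(S)$ is the category of $\cO_S^\dagger$-modules in $D^\dagger(\bA^m)$. It is therefore
a full subcategory of $\cO_S^\dagger$-modules in $D(\bA^m)$, which form a full subcategory of
$D(S)$. By the projection formula in \emph{loc.\ cit.}, the left adjoint of the inclusion is the
tensor product with
$\cO_S^\dagger\otimes_{\cO^\dagger_{\bA^m}}\cD^\dagger_{\bA^m}=\cD_S^\dagger$.
The other assertions hold because the embedding comes from a map of stacks natural in $S$.
\end{proof}

We call the objects of $D^\dagger(S)\subset D(S)$ \emph{convergent}.

\subsection{The specialization functor}
On a chart, let $\Sp M=\cD_S^\dagger\otimes_{\cD_S}M$. This functor is left adjoint to the
inclusion, so it does not depend on the coordinates. For a smooth map of charts
$f\colon S'\to S$, the natural map $\Sp f^*M\to f^\dagger\Sp M$ is an isomorphism. Indeed, if $f$
is \'etale, then both sides are $\cD^\dagger_{S'}\otimes_{\cD_S}M$. If $S'=S\times\bA^1$, the
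claim reduces to $\cD^\dagger_{\bA^1}/\cD^\dagger_{\bA^1}\partial=\cO^\dagger_{\bA^1}$. Any
smooth map is locally a composite of maps of these two kinds.

\begin{definition}
For a smooth stack $Y$, let $\Sp\colon D(Y)\to D^\dagger(Y)$ be the limit of these functors over
the charts $u\colon S\to Y$. Its right adjoint is
\begin{equation}\label{eq:iota}
\iota N=\varprojlim\nolimits_{u}u_*(N|_S).
\end{equation}
We say that $M$ is \emph{null} if $\Sp M=0$, that is, if $M$ is left orthogonal to the image of
$\iota$. We put $\cO_Y^\dagger=\iota(1)$, and let $\kappa_Y$ be the cone of
$\cO_Y\to\cO_Y^\dagger$.
\end{definition}

\begin{lemma}\label{lem:formal}
The following statements hold.
\begin{enumerate}
\item If $f$ is smooth, then $\Sp f^*=f^\dagger\Sp$ and $f_*\iota=\iota f_\dagger$. If $M$ is
null, then so is $M\boxtimes M'$ for every $M'$.
\item On a chart $S$, an object $M$ is null if and only if $\Gamma_{\dR}(S,M\otimes N)=0$ for
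all convergent $N$.
\item On a quasi-compact separated scheme $Z$, the functor $\iota$ is fully faithful, is
$\cS$-linear, and commutes with colimits and external products. The object $\kappa_Z$ is null,
and $\Sp(M\otimes\iota N)=\Sp M\otimes N$. For a map $f$ from $Z$ to a chart,
$\iota f^\dagger N=\cO_Z^\dagger\otimes f^*N$.
\item Let $f$ be a map of smooth stacks which is projective over every chart of the target. Then
$f^*\iota=\iota f^\dagger$, and $f_*$ preserves null objects. If $f$ is a closed immersion, then
$\Sp f_*=f_\natural\Sp$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from the construction and from adjunction.

(2) Transposition extends to $\cD_S^\dagger$ and turns $N$ into a right module $N^r$. We have
$\Gamma_{\dR}(S,M\otimes N)=N^r\otimes_{\cD_S}M=N^r\otimes_{\cD_S^\dagger}\Sp M$, and we may
take $N^r=\cD_S^\dagger$.

(3) Convergent objects are stable under tensor products. So by (2), on a chart the tensor
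product of a null object and a convergent object is null. This gives
$\Sp(M\otimes N)=\Sp M\otimes N$ on charts. For $Z$, the limit \eqref{eq:iota} is a finite
\v Cech complex for a cover by open charts. If $U$ and $U'$ are two of them, then $U\cap U'$ is
closed in $U\times U'$, so $\cO^\dagger_{U}\otimes\cO^\dagger_{U'}=\cO^\dagger_{U\cap U'}$ by
\eqref{eq:finite}. Hence $\cO_U^\dagger\otimes(\iota N)|_U=N|_U$. The assertions follow from
this identity and the \v Cech formula.

(4) The last two assertions follow from the first by adjunction. Since $f^*$ is a right adjoint,
it commutes with the limit \eqref{eq:iota}. By base change we may then assume that the target is
a chart $S$. By (3) we must show that $f^*\cO_S^\dagger=\cO_Z^\dagger$, where $Z$ is the source.
For finite maps this is \eqref{eq:finite}, so it remains to prove $\cO^\dagger_{\bP^m}=\cO$. The
finite cover $(\bP^1)^m\to\bP^m$ reduces this to $m=1$. There it is the exactness of
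\[
0\to K[x]\to K\langle x\rangle^\dagger\oplus K\langle x^{-1}\rangle^\dagger[x]
\to K\langle x^{\pm1}\rangle^\dagger\to0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:torsor}
Let $u\colon Z\to Y$ be a torsor under a product $G$ of general linear groups, and let
$N\in D^\dagger(Y)$. Then $\iota(u_\dagger u^\dagger N)=\iota N\otimes u_*\cO$. The counit
$\Sp\iota\to\mathrm{id}$ is invertible on $N$ if and only if it is invertible on
$u_\dagger u^\dagger N$.
\end{lemma}

\begin{proof}
Consider the objects of $D(Y)$ which are Zariski locally, on charts, finite sums of shifts of
$\cO$. They form a symmetric monoidal category in which every object is dualizable. This
category acts on $D(Y)$ and on $D^\dagger(Y)$, and $\Sp$ is linear for the actions. Hence
$\iota$ and the counit are linear too. The object $u_*\cO$ is locally
$\cO\otimes H^*_{\dR}(G_K)$, so it belongs to this category, and tensoring with it is
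conservative. Finally $N\otimes u_*\cO\to u_\dagger u^\dagger N$ is an isomorphism, because the
de Rham cohomology of $G_K$ equals the rigid cohomology of $G_k$.
\end{proof}

\section{Specialization and $\Gm$-actions}\label{s:gm}

Specialization does not commute with restriction to a closed subscheme. For instance, the delta
module at $p\in\bA^1(K)$ vanishes at $0$, while its specialization does not. In this section we
show that a $\Gm$-action removes the problem.

\subsection{Hyperbolic restriction}

\begin{proposition}\label{prop:hyp}
Let $\Gm$ act on a smooth quasi-projective $V$-scheme $Z$, with fixed locus $Z^0$ and attractor
$Z^+$. Let $\sfp\colon Z^+\to Z$ and $\sfq\colon Z^+\to Z^0$ be the natural maps. If
$M\in D(Z)$ is pulled back from $[Z/\Gm]$, then
\[
\Sp\sfq_*\sfp^*M\cong\sfq_\dagger\sfp^\dagger\Sp M .
\]
\end{proposition}

\begin{proof}
There is a natural map from the left side to the right side, and we check it near a closed point
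of $Z^0_k$. By Sumihiro's theorem we may take $Z$ affine. Since $\Gm$ is linearly reductive,
after inverting an invariant function we may assume that $Z$ has homogeneous \'etale coordinates
$(x^+,x^0,x^-)$, of positive, zero and negative weights. We may also assume that
$Z^+=\{x^-=0\}$, and that it is the product of $Z^0$ and the affine space with coordinates
$x^+$.

Then $\sfq_*\sfp^*$ is the Koszul complex of the commuting operators $x^-$ and $\partial^+$. By
Lemma \ref{lem:formal}(1) and (4), the same complex computes $\sfq_\dagger\sfp^\dagger$ on
convergent modules. Write differential operators with $\partial^+$ on the left and with
$\partial^0,\partial^-$ on the right. The two sides become $B\otimes_{\cD_Z}M$ and
$B^\dagger\otimes_{\cD_Z}M$, for the right $\cD_Z$-modules
\[
B=\cD^\dagger_{Z^0}\otimes\Kb[x^+,\partial^-]\ \subset\
B^\dagger=\cD^\dagger_{Z^0}\otimes\Kb\langle x^+,\partial^-/\pi\rangle^\dagger .
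\]
The category $\Dmod([Z/\Gm]_{\Kb})$ is generated by the objects induced from the characters
$m\in\mathbb Z$ of $\Gm$. Their pullbacks to $Z$ are the cones of right multiplication by
$\theta-m$ on $\cD_Z$, where $\theta$ is the Euler vector field. So it suffices to show that
$\theta-m$ is invertible on $B^\dagger/B$.

Let $w_+$ be the sum of the weights of the coordinates $x^+$. Then $\theta\equiv-w_+$ modulo the
right ideal generated by $x^-$ and $\partial^+$. If $b$ is a monomial in $x^+,\partial^-$ of
weight $w$, then $b\theta=\theta b-wb$. Hence $\theta-m$ acts on $\cD^\dagger_{Z^0}\cdot b$ by
the integer $-(w+w_++m)$. The variables $x^+$ and $\partial^-$ all have positive weight. So this
integer is nonzero for all but finitely many $b$, and it grows linearly with the degree of $b$.
The $p$-adic norm of its inverse is at most its archimedean size, so division by it preserves
overconvergence.
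\end{proof}

\subsection{Stacks of sheaves on the curve}
Let $\Coh$ be the stack of coherent sheaves on $X$, and $\Coh_r$ its part of rank $r$. For a
line bundle $\Lambda$, let $\cY^\Lambda$ be the stack of pairs $(Q,s)$, where $Q$ is a coherent
sheaf and $s\colon\Lambda\to Q$ is injective on every fiber. The map $(Q,s)\mapsto Q/\Lambda$
makes $\cY^\Lambda$ a vector bundle stack over $\Coh$. Both stacks are smooth.

\begin{corollary}\label{cor:split}
The following statements hold.
\begin{enumerate}
\item Let $\mathrm{Fl}$ be the stack of coherent sheaves with a filtration of length $d$, with
its maps $\sfp\colon\mathrm{Fl}\to\Coh$ and $\sfq\colon\mathrm{Fl}\to\Coh^{\times d}$. Then
$\sfq_*\sfp^*$ preserves null objects.
\item Let $Y=\Coh$ (resp.\ $Y=\cY^\Lambda$). Let $\cZ\subset\Coh\times Y$ be an open substack
whose points $(A,B)$ satisfy $\Ext^1(B,A)=0$ (resp.\ $\Ext^1(B/\Lambda,A)=0$). Let
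$\delta\colon\cZ\to Y$ send $(A,B)$ to $A\oplus B$. If $M\in D(Y)$ and $\delta^*M=0$, then
$\Supp\Sp M$ does not meet $\delta(\cZ_k)$. The same is true after multiplying $\cZ$ and $Y$ by
a smooth stack.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose a very negative line bundle $\mathcal L$. Let $Z$ classify the objects of $Y$ of a fixed
class, whose sheaf $Q$ is generated by $\Hom(\mathcal L,Q)$ and has $\Ext^1(\mathcal L,Q)=0$,
together with a basis of $\Hom(\mathcal L,Q)$. This is a quasi-projective scheme, smooth over
$Y$. Let $\Gm$ act by scaling blocks of basis vectors with distinct weights. For pairs, give
weight $0$ to the block which corresponds to $B$. Then $Z^0$ classifies graded objects with a
homogeneous basis, and $Z^+$ classifies filtered objects with an adapted basis. As $\mathcal L$
and the blocks vary, the schemes $Z^0$ form a smooth cover of the stack of graded objects.

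In (1), the map $Z^+\to Z^0\times_{\Coh^{\times d}}\mathrm{Fl}$ is a bundle of affine spaces. So
the pullback of $\sfq_*\sfp^*M$ to $Z^0$ is the hyperbolic restriction of $M|_Z$, and
Proposition \ref{prop:hyp} applies.

In (2), work over an affine open subset of $Z^0$ which maps to $\cZ$. The universal extension
over $Z^+$ splits, so the map $Z^+\to Y$ factors through $\sfq$. By $\bA^1$-invariance,
Proposition \ref{prop:hyp} reads $\Sp(M|_{Z^0})\cong(\Sp M)|_{Z^0}$, and the left side is zero.
An extra factor with trivial action changes nothing.
\end{proof}

\section{Specialization is a localization}\label{s:loc}

\subsection{Acyclicity of the diagonal}
The aim of this section is the following theorem.

\begin{theorem}\label{thm:loc}
Let $Y$ be $\Bun_n$, or a quasi-compact open substack of $\Coh$. Then
$\iota\colon D^\dagger(Y)\to D(Y)$ is fully faithful.
\end{theorem}

It follows that the fiber of $M\to\iota\Sp M$ is null for every $M\in D(Y)$. The geometric input
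is the next proposition.

\begin{proposition}\label{prop:diag}
Let $S$ and $S'$ be charts of $\Coh$, let $Z=S\times_{\Coh}S'$, and let
$f\colon Z\to S\times S'$ be the natural map. Then $f_*\kappa_Z$ is null.
\end{proposition}

\begin{proof}
We may assume that the universal sheaves $A$ over $S$ and $B$ over $S'$ have the same nonzero
numerical class. The functor $\Hom(A,B)$ is represented by a closed cone $H$ in a trivial vector
bundle $\bV$ over $S\times S'$. The scheme $Z$ is the open subscheme of isomorphisms in $H$. Let
$j\colon Z\to\bV$ be the inclusion.

\emph{Step 1: the support of $\Sp j_*\cO$ lies in $Z_k$.}
It is contained in $H_k$. The object $j_*\cO$ is equivariant under scaling, and its restriction
to the zero section vanishes. By Proposition \ref{prop:hyp}, the support does not meet the zero
section. We reduce the general case to this one.

The support depends only on the pair $(H,Z)$, and its formation commutes with smooth base change
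on $H$. This follows from Lemma \ref{lem:formal}(1) and (4), because locally two embeddings of
$H$ are related by closed immersions of the ambient schemes, and a smooth map to $H$ extends to
a smooth map to the ambient scheme.

Let $\mathcal H$ be the derived stack of maps $A\to B$ between coherent sheaves. Taking the cone
gives a map from $\mathcal H$ to the derived stack $\mathrm{Perf}$ of perfect complexes on $X$
\cite{TV07}. Its fiber over $C$ is open in the stack of complexes $B$ with a map to $C$. So its
relative tangent complex is $\RHom(B,A)[1]$. On a curve this complex lies in degrees $-1$ and
$0$, and therefore $\mathcal H\to\mathrm{Perf}$ is smooth. The locus of isomorphisms is the
preimage of the zero complex.

Now let $\xi\in H_k\smallsetminus Z_k$ correspond to $\varphi\colon A\to B$. The kernel and
cokernel of $\varphi$ have the same nonzero class. Since $\Ext^2$ vanishes, the cone of
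$\varphi$ is isomorphic to the cone of the zero map $\ker\varphi\to\operatorname{coker}\varphi$.
That zero map gives a point $\xi_0$ on the zero section of a scheme $H_0$ of the same kind as
$H$. A smooth atlas of $\mathcal H\times_{\mathrm{Perf}}\mathcal H$ now provides a scheme which
is smooth over both $H$ and $H_0$, has a point above $\xi$ and $\xi_0$, and on which the two
loci of isomorphisms agree. Hence $\xi$ is not in the support.

\emph{Step 2.}
Let $\bar Z=Z/\Gm$, with its embedding $\bar\jmath$ in $P=\bP(\bV)$. It is closed in an open
subscheme $e\colon P^\circ\to P$. By Step 1, $\Sp\bar\jmath_*\cO$ is supported in $P^\circ_k$.
Lemma \ref{lem:formal} gives
$\bar\jmath_*\cO^\dagger_{\bar Z}=\bar\jmath_*\cO\otimes\iota(e_\dagger1)$, and hence
\[
\Sp\bar\jmath_*\cO^\dagger_{\bar Z}=(\Sp\bar\jmath_*\cO)\otimes e_\dagger1=\Sp\bar\jmath_*\cO ,
\]
the last equality by excision. So $\bar\jmath_*\kappa_{\bar Z}$ is null. Since $P$ is projective
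over $S\times S'$, the pushforward of $\kappa_{\bar Z}$ to $S\times S'$ is null. Finally, let
$h\colon Z\to\bar Z$ be the quotient map. By Lemma \ref{lem:torsor},
$h_*\kappa_Z=\kappa_{\bar Z}\otimes h_*\cO$, which is an extension of two shifts of
$\kappa_{\bar Z}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc} for quasi-compact $Y$]
We show that the counit is invertible. We may assume that $Y$ is connected, hence a quotient of
a quasi-projective scheme by a general linear group. By Lemma \ref{lem:torsor} and a finite
\v Cech resolution, it suffices to treat the objects $u_\dagger N$, where $u\colon S\to Y$ is a
chart and $N\in D^\dagger(S)$.

Let $S'$ be a second chart, and let $\pr,\pr'$ be the projections from $Z=S\times_YS'$. By base
change and Lemma \ref{lem:formal},
\[
(\iota u_\dagger N)|_{S'}=\pr'_*\pr^*N,\qquad
(u_\dagger N)|_{S'}=\pr'_*(\cO_Z^\dagger\otimes\pr^*N).
\]
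We must show that the cone $C=\pr'_*(\kappa_Z\otimes\pr^*N)$ of the map between them is null.
For convergent $N'$ on $S'$, we have
\[
\Gamma_{\dR}(S',C\otimes N')=\Gamma_{\dR}\bigl(S\times S',f_*\kappa_Z\otimes(N\boxtimes N')\bigr),
\]
which vanishes by Proposition \ref{prop:diag}. We conclude by Lemma \ref{lem:formal}(2).
\end{proof}

\subsection{Restriction to open substacks}
In general $\iota$ does not commute with restriction to an open substack. To pass to $\Bun_n$ we
need enough open substacks for which it does.

\begin{definition}
An open immersion $j\colon U\to Y$ is \emph{admissible} if $\Supp\Sp j_*M\subset U_k$ for every
$M\in D(U)$.
\end{definition}

This property is stable under composition, and under restriction to an open substack of $Y$.

\begin{lemma}\label{lem:adm}
Let $Y$ be a quotient of a smooth quasi-projective scheme by a product of general linear groups,
and let $U\subset Y$ be admissible. Then $(\iota N)|_U=\iota(N|_U)$ for all $N\in D^\dagger(Y)$.
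\end{lemma}

\begin{proof}
The claim holds for $j_\dagger j^\dagger N$, because $\iota j_\dagger=j_*\iota$. So we may assume
that $N|_U=0$, and we must show that $(\iota N)|_U=0$. As above, Lemma \ref{lem:torsor} and a
\v Cech resolution reduce us to $N=u_\dagger N_0$, where $u\colon S\to Y$ is a chart and $N_0$
vanishes over $U$.

Let $u'\colon S'\to Y$ be a chart which factors through $U$. By base change and the projection
formula, the object of $\cS$ underlying $(u_*N_0)|_{S'}$ is
\[
\Gamma_{\dR}(S,N_0\otimes u^*u'_*\cD_{S'})
=\Gamma_{\dR}\bigl(S,N_0\otimes u^\dagger\Sp u'_*\cD_{S'}\bigr),
\]
where the equality is Lemma \ref{lem:formal}(2). By admissibility $\Sp u'_*\cD_{S'}$ is
supported in $U_k$. The two factors have disjoint supports, so their tensor product is zero.
\end{proof}

For an integer $c>g$, let $\Bun_n^{\le c}\subset\Bun_n$ be the open substack of bundles $E$ such
that every subbundle of rank $i$ has degree at most $i\mu(E)+c\,i(n-i)$. It is quasi-compact in
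each degree, and these substacks exhaust $\Bun_n$.

\begin{lemma}\label{lem:HN}
The inclusions $\Bun_n\subset\Coh_n$ and $\Bun_n^{\le c}\subset\Bun_n$ are admissible, and remain
so after multiplication by a smooth stack.
\end{lemma}

\begin{proof}
We use Corollary \ref{cor:split}(2). It suffices to find $\cZ$ such that $\delta$ maps $\cZ$
into the complement and reaches every point of its special fiber.

For the first inclusion, take $A$ a nonzero torsion sheaf and $B$ a vector bundle.

For the second, take the pairs of bundles with $\Ext^1(B,A)=0$ for which $A\subset A\oplus B$
violates the bound. Let $E$ lie outside $\Bun_n^{\le c}$. Choose $i$ at which the
Harder--Narasimhan polygon of $E$ exceeds $i\mu(E)+c\,i(n-i)$ by the largest amount. At this $i$
the slope of the polygon drops by at least $2c$, which exceeds $2g-2$. Let $A$ be the
corresponding subbundle and $B=E/A$. Then $\Ext^1(B,A)=0$ by Serre duality, and so
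$E\cong A\oplus B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc} for $\Bun_n$]
Work in a fixed degree. Both categories are limits over $c$ of those of $\Bun_n^{\le c}$. By
Lemmas \ref{lem:adm} and \ref{lem:HN}, the functors $\iota$ of these substacks commute with
restriction. So their limit is the right adjoint of $\Sp$, that is,
\begin{equation}\label{eq:trunc}
(\iota N)|_{\Bun_n^{\le c}}=\iota\bigl(N|_{\Bun_n^{\le c}}\bigr).
\end{equation}
The counit is invertible by the quasi-compact case.
\end{proof}

\subsection{Constant terms and Eisenstein series}
Let $n=a+b$ with $a,b>0$, and put $\Bun_L=\Bun_a\times\Bun_b$. The stack of extensions of
bundles defines the constant term functor
$\CT=\sfq_*\sfp^*\colon D(\Bun_n)\to D(\Bun_L)$. It has a left adjoint $\Eis$ \cite{DG16}.

\begin{proposition}\label{prop:eis}
Both $\CT$ and $\Eis$ preserve null objects.
\end{proposition}

\begin{proof}
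For $\CT$ this is Corollary \ref{cor:split}(1), whose proof only involves the open substack
$\Bun_n$ in this case.

For $\Eis$, we must show that $\CT(\iota N)$ is right orthogonal to null objects. It suffices to
show that its restriction to $U$ lies in the image of $\iota$, where $U$ is the part of
$\Bun_a^{\le c}\times\Bun_b^{\le c}$ with fixed degrees.

Choose $c'$ such that all extensions of points of $U$ lie in $\Bun_n^{\le c'}$. Let
$\mathrm{Fl}'$ be the stack of subsheaves $A\subset E$, with $E\in\Bun_n^{\le c'}$ and with the
ranks and degrees prescribed by $U$. The map $\sfp\colon\mathrm{Fl}'\to\Bun_n^{\le c'}$ is
projective. The map $\sfq$ is smooth, with values in a quasi-compact open substack
$Y\subset\Bun_a\times\Coh_b$ which contains $U$. By \eqref{eq:trunc} and Lemma
\ref{lem:formal}(1) and (4), the object $\sfq_*\sfp^*\iota N\in D(Y)$ is in the image of
$\iota$. Its restriction to $U$ is $\CT(\iota N)|_U$. Since $U\subset Y$ is admissible, Lemma
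\ref{lem:adm} finishes the proof.
\end{proof}

\section{The stack of convergent isocrystals}\label{s:spec}

\subsection{The equivalence in characteristic $0$}\label{ss:char0}
Consider the stack of inclusions $E\subset E'$ of bundles of rank $n$ whose quotient has length
one, supported at a point $x$. Let $h$ and $h'$ be the maps which remember $E$ and $E'$. Both
$(h,x)$ and $(h',x)$ are smooth projective maps to $\Bun_n\times X$. The Hecke functors are
\[
\mathrm H=(h,x)_*h'^*,\qquad \mathrm H^\dagger=(h,x)_\dagger h'^\dagger .
\]
Put $L_r=\Omega^{\,r-(n+1)/2}$. Let $\Bun_N$ be the stack of filtered bundles with graded pieces
$L_n,\dots,L_1$, the subbundle being $L_n$. The sum of the $n-1$ extension classes in
$H^1(X,\Omega)$ is a function $\phi$ on $\Bun_N$. The first Whittaker coefficient is
\[
\coeff(M)=\Gamma_{\dR}\bigl(\Bun_N,M|_{\Bun_N}\otimes e^{\pi\phi}\bigr).
\]
The constant $\pi$ is immaterial in characteristic $0$, since the torus rescales $\phi$.

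Let $\Psi\colon\ICN(\LS_n)\to\QCoh(\LS_n)$ be the natural functor, and $\Xi$ its fully faithful
left adjoint. For a maximal parabolic $P$ with Levi quotient $L$, we write
$\Eis^{\spec}=\sfp_*\sfq^*$ for the functor attached to $\LS_L\leftarrow\LS_P\to\LS_n$.

\begin{theorem}[{\cite{GLC}}]\label{thm:GLC}
There is an equivalence $\bL\colon\Dmod(\Bun_{n,\Kb})\cong\ICN(\LS_n)$, and likewise for Levi
subgroups, under which:
\begin{enumerate}
\item $\mathrm H$ corresponds to $\sigma\otimes-$;
\item $\coeff$ corresponds to $\Gamma(\LS_n,\Psi(-))$;
\item $\Eis$, precomposed with the twist of each factor of $\Bun_L$ by a fixed power of
$\Omega^{1/2}$, corresponds to $\Eis^{\spec}$.
\end{enumerate}
\end{theorem}

Properties (1) and (2) are in Part I of \cite{GLC}, property (3) is in Part III, and Part V shows
that $\bL$ is an equivalence. The square root of $\Omega$ trivializes the half twist used there,
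and we have fixed the choice between $\sigma$ and $\sigma^\vee$ so that (1) holds. From now on
we include the twist of (3) in $\Eis$ and $\CT$. It is defined over $V$, so Proposition
\ref{prop:eis} is not affected.

\begin{discussion}\label{gen}
We also use two generation statements.
\begin{enumerate}
\item The category $\QCoh(\LS_n)$ is compactly generated by perfect complexes \cite{AG15}. It is
also generated by tensor products of objects $\Gamma_{\dR}(X,\sigma\otimes G)$ and
$\Gamma_{\dR}(X,\sigma^\vee\otimes G)$, with $G$ a $D$-module on $X_{\Kb}$. Indeed, it is a
localization of $\mathrm{Rep}(\GL_n)_{\mathrm{Ran}}$ \cite[Section 4.3]{Gai15}, and every
irreducible representation is a summand of a tensor product of copies of the standard
representation and its dual.
\item The category $\ICN(\LS_n)$ is generated by the image of $\Xi$ and the images of the
functors $\Eis^{\spec}$ for maximal parabolics \cite[Section 13.3]{AG15}.
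\end{enumerate}
\end{discussion}

All of this remains true after tensoring with $\cS$. We put $\cQ=\QCoh(\LS_n)_\blacksquare$. It
acts on $D(\Bun_n)$ through $\bL$, and we denote the action by $*$.

\subsection{The convergent locus}
We regard $D^\dagger(X)$ as a full subcategory of $D(X)$ through $\iota$. By Lemma
\ref{lem:formal}(3), for any $\cS$-linear category $\cM$ the functor
$\cM\otimes D^\dagger(X)\to\cM\otimes D(X)$ is fully faithful. Its image is the right orthogonal
of the objects $F\boxtimes G$ with $G$ null. If $\cM$ is a $\cQ$-module, we call $F\in\cM$
\emph{Hecke-convergent} when $\sigma\otimes F$ lies in $\cM\otimes D^\dagger(X)$.

\begin{proposition}\label{prop:oconv}
Let $\mathcal I\subset\cQ$ be the localizing tensor ideal generated by the objects
$\Gamma_{\dR}(X,\sigma^\vee\otimes G)$, with $G\in D(X)$ null. There is a triangle
$J\to\cO\to\cO^{\conv}$ in $\cQ$, with $J\in\mathcal I$ and $\cO^{\conv}$ an idempotent algebra.
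In any $\cQ$-module, the Hecke-convergent objects are exactly the $\cO^{\conv}$-modules.
\end{proposition}

\begin{proof}
Since $X$ is proper, the functor $\sigma\otimes-\colon\cM\to\cM\otimes D(X)$ has the left adjoint
$\Gamma_{\dR}(X,\sigma^\vee\otimes-)$. So the Hecke-convergent objects form the right orthogonal
of $\mathcal I\otimes\cM$.

Let $\cO\to\cO^{\conv}$ be the projection of the unit to the right orthogonal of $\mathcal I$,
and let $J\in\mathcal I$ be its fiber. Since $\sigma\otimes\cO^{\conv}$ lies in
$\cQ\otimes D^\dagger(X)$, the object $\cO^{\conv}\otimes F$ is Hecke-convergent for every
$F\in\cM$. Also $J\otimes F$ lies in $\mathcal I\otimes\cM$. Therefore
$F\to\cO^{\conv}\otimes F$ is the projection to Hecke-convergent objects. Taking
$F=\cO^{\conv}$ gives the idempotence.
\end{proof}

\begin{definition}\label{def:LSconv}
Let $A$ be a commutative algebra in $\cS$. An $A$-point of $\LS_n$ is a point with values in the
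connective cover of $A(*)$. It defines an object $\sigma_A\in\mathrm{Mod}_A\otimes D(X)$. We let
$\LS_n^{\conv}(A)$ consist of the points for which $\sigma_A$ lies in
$\mathrm{Mod}_A\otimes D^\dagger(X)$, that is, descends to $X_k^{\arith/K}$. By Proposition
\ref{prop:oconv} this says that $A$ is an $\cO^{\conv}$-algebra, so $\LS_n^{\conv}$ is the
relative spectrum of $\cO^{\conv}$. Accordingly we put
\[
\QCoh(\LS_n^{\conv})=\mathrm{Mod}_{\cO^{\conv}}(\cQ),\qquad
\ICN(\LS_n^{\conv})=\mathrm{Mod}_{\cO^{\conv}}\bigl(\ICN(\LS_n)_\blacksquare\bigr).
\]
The \emph{universal convergent isocrystal} is $\sigma^{\conv}=\sigma\otimes\cO^{\conv}$.
\end{definition}

\begin{remark}
For an affinoid $K$-algebra $A$, rigid GAGA shows that the flat bundles on $X_A$ which satisfy
this condition are exactly the vector bundles on the base change of $X_k^{\arith/K}$ to $A$. By
\ref{facts}(4), the $\Kb$-points of $\LS_n^{\conv}$ are the convergent isocrystals of rank $n$.
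We test on all solid algebras so that automorphism groups remain algebraic groups.
\end{remark}

\begin{lemma}\label{lem:hecke}
Null objects of $D(\Bun_n)$ are stable under the action of $\cQ$, and $J*M$ is null for every
$M$. In particular, every object in the image of $\iota$ is Hecke-convergent.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:GLC}(1) and adjunction,
\[
\Gamma_{\dR}(X,\sigma\otimes G)*M=h_*(h',x)^*(M\boxtimes G),\qquad
\Gamma_{\dR}(X,\sigma^\vee\otimes G)*M=h'_*(h,x)^*(M\boxtimes G).
\]
Each is a smooth pullback followed by a projective pushforward. By Lemma \ref{lem:formal}, each
is null as soon as $M$ or $G$ is null. The first assertion follows from \ref{gen}(1), and the
second from $J\in\mathcal I$. For the last, the map $J*\iota N\to\iota N$ is zero, so $\iota N$
is a retract of $\cO^{\conv}*\iota N$.
\end{proof}

\section{Whittaker coefficients}\label{s:whit}

\subsection{The Whittaker sheaf}
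Let $\cK_n\subset D(\Bun_n)$ be the full subcategory of objects which are both null and
Hecke-convergent. Our goal is to prove that $\cK_n=0$. This section contains the main step.

\begin{theorem}\label{thm:whit}
If $M\in\cK_n$, then $\coeff(M)=0$.
\end{theorem}

\begin{construction}\label{con:W}
Let $\Delta$ be the sum of more than $2ng$ disjoint sections of $X\to\operatorname{Spec}V$. Put
$\Lambda_r=L_r(-\Delta)$ and $d=n\deg\Delta$. Then
\begin{equation}\label{eq:vanish}
\Ext^1(\Lambda_n,L_r)=0\qquad(1\le r\le n).
\end{equation}
Let $\mathcal T_d\subset\Coh_0$ be the stack of torsion sheaves of length $d$. Let $\mathcal W$
classify a point $F$ of $\Bun_N$ together with an inclusion $F(-\Delta)\subset E$ into a vector
bundle of rank $n$ and degree $0$. Let $a\colon\mathcal W\to\Bun_n$ remember $E$, and let
$b\colon\mathcal W\to\mathcal T_d$ remember $E/F(-\Delta)$. For $M\in D(\Bun_n)$, define
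\[
W(M)=b_*(a^*M\otimes e^{\pi\phi})\in D(\mathcal T_d).
\]
Let $i\colon\mathcal B\to\mathcal T_d$ be the closed substack of sheaves locally isomorphic to
$\cO_\Delta^{\oplus n}$. It is the classifying stack of $\GL_n^{\deg\Delta}$, and
$b^{-1}(\mathcal B)=\{E=F\}=\Bun_N$.
\end{construction}

The two hypotheses on $M$ are used separately, in the following two propositions.

\begin{proposition}\label{prop:Wnull}
If $M$ is null, then $i^\dagger\Sp W(M)=0$.
\end{proposition}

\begin{proposition}\label{prop:Wconv}
If $M$ is Hecke-convergent, then $W(M)\to\iota\Sp W(M)$ is an isomorphism.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:whit}]
By the two propositions and Lemma \ref{lem:formal}(4),
\[
i^*W(M)=\iota\, i^\dagger\Sp W(M)=0.
\]
By base change, $i^*W(M)$ is the pushforward of $M|_{\Bun_N}\otimes e^{\pi\phi}$ along the smooth
map $\Bun_N\to\mathcal B$. Applying the right adjoint of the pullback $\cS\to D(\mathcal B)$
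gives $\coeff(M)=0$.
\end{proof}

\subsection{Supports along the chain of Fourier transforms}
Here we prove Proposition \ref{prop:Wnull}. For $1\le r\le n$, let $\cY_r$ be the part of
$\cY^{\Lambda_r}$ where $Q$ has rank $r$. It has two maps
\[
\rho_r\colon\cY_r\to\Coh_r,\quad(Q,s)\mapsto Q,\qquad\qquad
\tau_r\colon\cY_r\to\Coh_{r-1},\quad(Q,s)\mapsto Q/\Lambda_r .
\]
Over $Q\in\Coh_{r-1}$, a point of $\cY_r$ is an extension class $e\in\Ext^1(Q,\Lambda_r)$, and a
point of $\cY_{r-1}$ is an injective map $s\in\Hom(\Lambda_{r-1},Q)$. Since
$\Lambda_r=\Lambda_{r-1}\otimes\Omega$, Serre duality pairs them. For $r\ge2$ we define
\[
\Phi\colon D(\cY_r)\to D(\cY_{r-1}),\qquad
\Phi N=\pr_{2*}\bigl(\pr_1^*N\otimes e^{\pi\langle e,s\rangle}\bigr),
\]
using the projections from $\cY_r\times_{\Coh_{r-1}}\cY_{r-1}$.

Let $j$ be the inclusion in $\Coh_n$ of the stack of bundles of degree $0$. Put
\[
N_n=\rho_n^*j_*M,\qquad N_{r-1}=\Phi N_r .
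\]
The fiber product of $\cY_n,\dots,\cY_1$ classifies filtered sheaves whose graded pieces are
$\Lambda_n,\dots,\Lambda_1$ and a torsion sheaf. On it, the sum of the pairings is $\phi$. So
base change gives
\begin{equation}\label{eq:W}
W(M)=\tau_{1*}N_1 .
\end{equation}
The map $\rho_n$ is not smooth, so the objects $N_r$ need not be null when $M$ is. We can
nevertheless bound their supports after specialization.

\begin{lemma}\label{lem:fourier}
Let $\Gamma$ be a constructible subset of the special fiber of $\Coh_{r-1}$, and let
$N\in D(\cY_r)$. Suppose that $\Supp\Sp N$ does not meet $\tau_r^{-1}(\Gamma)$.
\begin{enumerate}
\item If $r\ge2$, then $\Supp\Sp\Phi N$ does not meet $\rho_{r-1}^{-1}(\Gamma)$.
\item If $r=1$, then $\Supp\Sp\tau_{1*}N$ does not meet $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over a small chart $S$ of $\Coh_{r-1}$, and replace $\Gamma$ by a locally closed subset
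of $S_k$. By excision, there is an object $1_\Gamma\in D^\dagger(S)$ with the following property:
an arithmetic $D$-module on a stack over $S$ has no support above $\Gamma$ if and only if its
tensor product with $1_\Gamma$ vanishes.

(1) Represent $\RHom(\Lambda_{r-1},Q)$ by a complex $\bV\to\bV_1$ of trivial vector bundles on
$S$. Then $\cY_r$ pulls back to $[\bV^\vee/\bV_1^\vee]$. The stack $\cY_{r-1}$ pulls back to an
open subscheme of the kernel of $\bV\to\bV_1$, hence to a closed subscheme of some open
$\bV^\circ\subset\bV$.

Let $\tilde N$ be the pullback of $N$ to $\bV^\vee$. It is invariant under translation by
$\bV_1^\vee$, so its Fourier transform $\Four\tilde N$, with kernel
$e^{\pi\langle\,,\rangle}$, is supported on the kernel of $\bV\to\bV_1$. On $\bV^\circ$, it is
the pushforward of $\Phi N$. By Lemma \ref{lem:formal}(4), it suffices to show that
$1_\Gamma\otimes\Sp\Four\tilde N=0$.

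Up to signs, $\Four$ is restriction of scalars along the automorphism of the Weyl algebra which
exchanges each linear coordinate $x$ with $\partial/\pi$. This automorphism extends to
$\cD^\dagger$; see \cite{Huy04} and \cite[Theorem 6.2.4]{Qin26}. So $\Four$ commutes with $\Sp$.
It also commutes with the tensor product with objects coming from $S$. Hence
$1_\Gamma\otimes\Sp\Four\tilde N=\Four(1_\Gamma\otimes\Sp\tilde N)=0$.

(2) Here $\cY_1$ pulls back to a vector bundle over $S$. Rescaling an extension class does not
change the pair $(Q,s)$, so the pullback of $N$ is $\Gm$-equivariant. Proposition \ref{prop:hyp}
gives $\Sp\tau_{1*}N=\tau_{1\dagger}\Sp N$, and we apply the projection formula.
\end{proof}

Let $\cZ_r\subset\Coh_0\times\cY_r$ be the open substack of points $(A,(B,s))$ with $A\ne0$ and
$\Ext^1(B/\Lambda_r,A)=0$. Let $\delta_r\colon\cZ_r\to\cY_r$ send such a point to
$(A\oplus B,(0,s))$.

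\begin{lemma}\label{lem:torsion}
For every $M$ and every $r$, we have $\delta_r^*N_r=0$. Consequently $\Supp\Sp N_r$ does not
meet $\delta_r(\cZ_{r,k})$.
\end{lemma}

\begin{proof}
The consequence is Corollary \ref{cor:split}(2). We prove the vanishing by descending induction.
For $r=n$ it holds because $A\oplus B$ is not a vector bundle.

Take a family $(A,(B,s))$ in $\cZ_{r-1}$ over an affine base. Let $\mathbb U$ be the vector
bundle $\Hom(\Lambda_{r-1},A)$. The restriction map $\Hom(B,A)\to\mathbb U$ is surjective.
Lifting $t\in\mathbb U$ to $\Hom(B,A)$ gives an automorphism of $A\oplus B$. So the family
$(A\oplus B,(t,s))$ is constant along $\mathbb U$, and $\delta_{r-1}^*N_{r-1}$ is the
pushforward along $\mathbb U$ of the pullback of $N_{r-1}$ to this family.

Now insert the definition of $\Phi$. An extension class of $A\oplus B$ by $\Lambda_r$ is a pair
$(e_A,e_B)$, with $e_A\in\mathbb U^\vee$. The variable $t$ occurs only in the factor
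$e^{\pi\langle e_A,t\rangle}$, whose pushforward along $\mathbb U$ is the delta module at
$e_A=0$. So only the restriction of $N_r$ to the locus $e_A=0$ contributes. There the extension
is $A\oplus B'$, with $\Lambda_r\subset B'$ and $B'/\Lambda_r=B$. Since $\Ext^1(B,A)=0$, this
family factors through $\delta_r$, and $N_r$ vanishes on it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Wnull}]
For $0\le r\le n$, let $\Gamma_r$ be the set of points in the special fiber of $\Coh_r$ which
are geometrically of the form
\[
E\oplus\cO_\Delta^{\oplus(n-r)},\qquad
\text{where $E$ has a filtration with graded pieces }L_r,\dots,L_1 .
\]
It is constructible, being the image of a stack of finite type. We claim that $\Supp\Sp N_r$
does not meet $\rho_r^{-1}(\Gamma_r)$, for $1\le r\le n$.

For $r=n$, the set $\Gamma_n$ consists of vector bundles, and $\rho_n$ is smooth above it by
\eqref{eq:vanish}. Since $M$ is null, the claim follows from Lemma \ref{lem:formal}(1).

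Assume the claim for $r$. We show that $\Supp\Sp N_r$ does not meet
$\tau_r^{-1}(\Gamma_{r-1})$. A geometric point of the latter set is an extension
\[
0\to\Lambda_r\to Q\to E\oplus\bigoplus_{x\in\Delta}A_x\to0,\qquad A_x=k(x)^{\oplus(n-r+1)} .
\]
There are two cases.
\begin{itemize}
\item The extension splits over some $A_x$. Then $Q=A_x\oplus B$, where $\Lambda_r\subset B$ and
$B/\Lambda_r$ is locally free at $x$. The point lies in the image of $\delta_r$, and Lemma
\ref{lem:torsion} applies.
\item It splits over no $A_x$. Then the preimage of $\bigoplus A_x$ in $Q$ is isomorphic to
$\Lambda_r(\Delta)\oplus\cO_\Delta^{\oplus(n-r)}$. As $\Lambda_r(\Delta)=L_r$, the sheaf $Q$
lies in $\Gamma_r$, and the claim for $r$ applies.
\end{itemize}
If $r\ge2$, Lemma \ref{lem:fourier}(1) now gives the claim for $r-1$. If $r=1$, Lemma
\ref{lem:fourier}(2) and \eqref{eq:W} show that $\Supp\Sp W(M)$ does not meet
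$\Gamma_0=\mathcal B_k$.
\end{proof}

\subsection{Convergence of the Whittaker sheaf}
Here we prove Proposition \ref{prop:Wconv}. The stack of torsion sheaves with a complete flag
has a projective map $\sfp$ to $\mathcal T_d$ and a smooth map $\sfq$ to $\mathcal T_1^{\,d}$,
where $\mathcal T_1=X\times B\Gm$. Put $\Res=\sfq_*\sfp^*$. The next lemma is a standard
consequence of Springer theory; compare \cite{Gun18}.

\begin{lemma}\label{lem:springer}
The functor $\Res\colon D(\mathcal T_d)\to D(\mathcal T_1^{\,d})$ is conservative.
\end{lemma}

\begin{proof}
The assertion means that the image of the left adjoint $\sfp_*\sfq^*$ generates. This property
is preserved by tensoring with $\cS$, so we may work with ordinary $D$-modules. Let $\Res N=0$.
It suffices to show that $N$ vanishes on each geometric fiber of the map from
$\mathcal T_{d,\Kb}$ to the symmetric power of the curve, the fibers over non-closed points
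included.

Up to nilpotents, such a fiber is a product of stacks $[\mathcal N_m/\GL_m]$, where
$\mathcal N_m$ is the nilpotent cone. By base change, the restriction of $N$ is right orthogonal
to the product of the Springer sheaves. The fiber has finitely many points, all with connected
stabilizers, so its category of $D$-modules is generated by the intersection complexes of the
orbits. For $\GL_m$, each of them is a summand of the Springer sheaf.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Wconv}]
Write $W=W(M)$, and let $v\colon X^d\to\mathcal T_1^{\,d}$ be the natural $\Gm^d$-torsor. We
first show that $v^*\Res W$ lies in the image of $\iota$.

By base change, $\Res W$ is the pushforward of $a^*M\otimes e^{\pi\phi}$ from the stack of chains
\[
F(-\Delta)=E_0\subset E_1\subset\dots\subset E_d=E
\]
with quotients of length one. The pushforward of the same object to $X^d$ is
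\[
(\coeff_\Delta\otimes\mathrm{id})(\mathrm H^dM),
\]
where $\coeff_\Delta$ is the Whittaker coefficient formed with $F(-\Delta)$ in place of $F$.
Since $M$ is an $\cO^{\conv}$-module, $\mathrm H^dM=(\sigma^{\conv})^{\boxtimes d}*M$. So this
pushforward lies in $D^\dagger(X)^{\otimes d}$, hence in the image of $\iota$ by Lemma
\ref{lem:formal}(3). The pushforward of $\cO$ along a $\Gm^d$-torsor is a finite extension of
shifts of $\cO$. Therefore $v^*\Res W$ is a finite extension of shifts of the displayed object,
and it also lies in the image of $\iota$.

Let $P$ be the fiber of $W\to\iota\Sp W$. It is null by Theorem \ref{thm:loc}. Consider the
triangle
\[
\Res P\otimes v_*\cO\longrightarrow\Res W\otimes v_*\cO\longrightarrow
\Res(\iota\Sp W)\otimes v_*\cO .
\]
The middle term is $v_*v^*\Res W$, which lies in the image of $\iota$ by Lemma
\ref{lem:formal}(1). So does the last term, by Lemma \ref{lem:formal}(1) and (4) and Lemma
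\ref{lem:torsor}. Thus the first term is right orthogonal to all null objects. It is itself null
by Corollary \ref{cor:split}(1), so it is zero. Hence $\Res P=0$, and $P=0$ by Lemma
\ref{lem:springer}.
\end{proof}

\section{The Langlands equivalence}\label{s:main}

\subsection{Proof of the main theorem}

\begin{theorem}\label{thm:main}
The functor $\iota$ identifies $D^\dagger(\Bun_n)$ with the full subcategory of
Hecke-convergent objects of $D(\Bun_n)$. Consequently $\bL^\dagger=\bL\circ\iota$ is an
equivalence
\[
D^\dagger(\Bun_n)\cong\ICN(\LS_n^{\conv}).
\]
It takes $\mathrm H^\dagger$ to $\sigma^{\conv}\otimes-$, and
$\bL^\dagger\Sp M=\cO^{\conv}\otimes\bL M$ for all $M\in D(\Bun_n)$.
\end{theorem}

Whittaker coefficients only see the quasi-coherent part of the spectral side. We reach the rest
by induction on the rank.

\begin{proposition}\label{prop:K}
For every $n$, we have $\cK_n=0$.
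\end{proposition}

\begin{proof}
\emph{Step 1: $\Psi\bL M=0$ for $M\in\cK_n$.}
By Lemma \ref{lem:hecke}, $\cK_n$ is stable under $\cQ$. So Theorems \ref{thm:whit} and
\ref{thm:GLC}(2) give
\[
\Gamma(\LS_n,F\otimes\Psi\bL M)=\coeff(F*M)=0
\]
for every perfect complex $F$. Now apply \ref{gen}(1).

Fix a maximal parabolic $P$, with Levi quotient $L=\GL_a\times\GL_b$. On
$\LS_L=\LS_a\times\LS_b$, put $\cO_L^{\conv}=\cO^{\conv}\boxtimes\cO^{\conv}$, and let $J_L$ be
the fiber of $\cO\to\cO_L^{\conv}$. The category $D(\Bun_L)$ is generated by external products.
So Lemma \ref{lem:hecke}, applied to each factor, shows that $J_L*M'$ is null for every
$M'\in D(\Bun_L)$.

\emph{Step 2: the object $\Theta=\sfp^*\cO^{\conv}\otimes\sfq^*J_L$ on $\LS_P$ is zero.}
Let $\lambda$ be a line bundle on $\LS_L$, and let $M'\in D(\Bun_L)$ correspond to $\Xi\lambda$.
By Proposition \ref{prop:eis} and Lemma \ref{lem:hecke}, the object
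$\cO^{\conv}*\Eis(J_L*M')$ lies in $\cK_n$. Step 1, Theorem \ref{thm:GLC}(3) and the projection
formula give
\[
\sfp_*(\Theta\otimes\sfq^*\lambda)=0 .
\]
Taking fibers at a point $x$ of the curve embeds $\LS_P$ as a closed substack of a Grassmann
bundle of $\sigma_x$ over $\LS_n$. The Pl\"ucker line bundle restricts to the pullback of a line
bundle on $\LS_L$. As it is relatively ample, letting $\lambda$ run over its powers gives
$\Theta=0$.

\emph{Step 3: for $M\in\cK_n$, the object $\CT M$ is a null $\cO_L^{\conv}$-module.}
It is null by Proposition \ref{prop:eis}. By Step 2 and the projection formula,
$\cO^{\conv}*\Eis(J_L*M')=0$ for \emph{every} $M'$. Since $M$ is an $\cO^{\conv}$-module,
\[
\Hom(J_L*M',\CT M)=\Hom\bigl(\cO^{\conv}*\Eis(J_L*M'),M\bigr)=0 .
\]
Taking $M'=\CT M$ shows that $\CT M$ is a retract of $\cO_L^{\conv}*\CT M$.

\emph{Step 4: conclusion.}
By induction on $n$, we have $\cK_a=\cK_b=0$. Let $M\in\cK_n$. Restrict $\CT M$ to a chart in
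the second variable, apply $\Sp$ in that variable, and forget the module structure over the
chart. The result is an object of $\cK_a$, hence zero. So $\CT M$ is null in the second variable
alone. Now restrict $\CT M$ to a chart in the first variable, and forget the module structure
over that chart. The result is an object of $\cK_b$, hence zero. Thus $\CT M=0$.

This holds for every maximal parabolic, so $\bL M$ is right orthogonal to the images of the
functors $\Eis^{\spec}$. By Step 1 it is right orthogonal to the image of $\Xi$. It is therefore
zero, by \ref{gen}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:loc} and Lemma \ref{lem:hecke}, the functor $\iota$ is fully faithful and
takes Hecke-convergent values. If $M$ is Hecke-convergent, then the fiber of $M\to\iota\Sp M$
lies in $\cK_n$, and it vanishes by Proposition \ref{prop:K}. This proves the first assertion.
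The equivalence follows from Proposition \ref{prop:oconv} and Theorem \ref{thm:GLC}. The formula
for $\bL^\dagger\Sp$ follows by passing to left adjoints.

In particular $\iota$ is $\cS$-linear and commutes with colimits. The category $D^\dagger(X)$ is
a retract of $D(X)$, hence dualizable. So the K\"unneth formula on charts gives
$D^\dagger(\Bun_n\times X)=D^\dagger(\Bun_n)\otimes D^\dagger(X)$, and the functor $\iota$ of the
product is $\iota\otimes\iota$. Since $h'$ is projective and $(h,x)$ is smooth, Lemma
\ref{lem:formal} gives $\iota\,\mathrm H^\dagger=\mathrm H\,\iota$. Theorem \ref{thm:GLC}(1)
then identifies $\mathrm H^\dagger$ with $\sigma^{\conv}\otimes-$.
\end{proof}

\subsection{Applications}
By Theorem \ref{thm:main}, the category $\QCoh(\LS_n^{\conv})$ acts on $D^\dagger(\Bun_n)$,
compatibly with the Hecke functor. For a point $\mathcal E\in\LS_n^{\conv}(A)$, we define the
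category of arithmetic Hecke eigensheaves with eigenvalue $\mathcal E$ as
\[
D^\dagger(\Bun_n)\otimes_{\QCoh(\LS_n^{\conv})}\mathrm{Mod}_A .
\]

\begin{corollary}\label{cor:eigen}
If $\mathcal E$ factors through the open substack of irreducible local systems, then its
category of arithmetic Hecke eigensheaves is equivalent to $\mathrm{Mod}_A$.
\end{corollary}

\begin{proof}
Since $\cO^{\conv}$ is idempotent, Theorem \ref{thm:main} identifies this category with
$\ICN(\LS_n)_\blacksquare\otimes_{\cQ}\mathrm{Mod}_A$. Over the irreducible locus, $\Psi$ is an
equivalence \cite[Proposition 13.3.3]{AG15}.
\end{proof}

\begin{corollary}\label{cor:lift}
If $X$ and $X'$ are two lifts of $X_k$, then their categories $\ICN(\LS_n^{\conv})$ are
equivalent, compatibly with the tensor products with the universal convergent isocrystals.
\end{corollary}

\begin{proof}
The category $D^\dagger(\Bun_n)$ and the functor $\mathrm H^\dagger$ depend only on $X_k$.
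\end{proof}

\end{document}
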